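\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\W}{W^{1,p}}

\title{\large\bf On dimension-free linear extensions of Sobolev functions\\
defined on arbitrary subsets of metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $1<p<\infty$ we describe the restrictions of $W^{1,p}$-functions to an
arbitrary measurable set, and we construct a linear extension operator whose
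norm is bounded independently of the set and of the dimension. No doubling
condition is assumed. The results apply to $\R^n$, to weighted Riemannian
manifolds with Ricci curvature bounded below, and to the Wiener space. On general
metric measure spaces linear extension is shown to fail even for regular sets.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{{\it Math Subject Classification} 46E35, 46E36, 60G46}}

\section{Main definitions and results.}

Let $(X,d)$ be a complete separable metric space with a $\sigma$-finite Borel
measure $\mu$, and let $S\subset X$ be measurable. We ask which functions on $S$
are restrictions of first order Sobolev functions, and whether they can be
extended by a bounded linear operator. We answer both questions for every $S$, on
a class of spaces which need not be doubling or finite dimensional.

Given a Banach space $\mathcal A$ of functions on $X$, we write $\mathcal A|_S$
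for the space of their restrictions to $S$, taken up to null sets and endowed with
the quotient norm. An {\it extension operator} is a right inverse of the
restriction map. The Haj{\l}asz space $M^{1,p}(X)$, see \cite{H}, is formed by
those $F\in L^p(X)$ which admit a {\it generalized gradient} $g\in L^p(X)$, that
is,
$$
|F(x)-F(y)|\le d(x,y)(g(x)+g(y))
$$
for all $x,y$ outside a null set. Its norm is $\|F\|_p+\inf\|g\|_p$. The set $S$ is
called {\it regular} if $\mu(B(x,r))\le C\mu(B(x,r)\cap S)$ for all $x\in S$ and
$0<r\le\delta$, with some $C,\delta>0$.

Our starting point is the work of Shvartsman \cite{S1}. For a regular set $S$ and
a measure which is doubling and reverse doubling, he described $M^{1,p}(X)|_S$ by
means of a sharp maximal function and constructed a bounded linear extension
operator. His method rests on a Whitney covering, and the resulting bounds grow
with the doubling constant. Theorem \ref{T3} below shows that doubling cannot
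simply be omitted. We shall replace it by a lower bound for the curvature, and we
shall use the heat semigroup in place of averages over balls.

Let us describe the setting. We suppose that $X$ carries a $\mu$-symmetric
diffusion process $(Z_s)_{s\ge0}$ with infinite lifetime. Let $P_t=e^{-tL}$,
$L\ge0$, be its semigroup. We let $\PP=\int\PP_x\,d\mu(x)$ denote the law of the
process started from $\mu$; this measure may be infinite. We suppose that the
energy is given by a length of the gradient,
$\|L^{1/2}F\|_2^2=\int|\nabla F|^2d\mu$, and that It\^o's formula holds in the
following form: for $F\in W^{1,2}(X):=D(L^{1/2})$ the martingale
\begin{equation}\label{ito}
M_s=(P_{1-s}F)(Z_s),\quad 0\le s\le1,\quad\text{is continuous and}\quad
d\langle M\rangle_s=2|\nabla P_{1-s}F|^2(Z_s)\,ds.
\end{equation}
This is the usual situation for a strongly local Dirichlet form with a carr\'e du
champ, see \cite{BGL,FOT}. By $\W(X)$ we denote the corresponding Sobolev space,
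with the norm $\|F\|_p+\|\,|\nabla F|\,\|_p$. Throughout, $1<p<\infty$ and
$p'=p/(p-1)$.

\begin{definition}
We call $X$ a Bakry--\'Emery space with constants $K,R$ (for the exponent $p$) if
the following two conditions hold.

{\rm(G)} $|\nabla P_tF|\le K\,P_t|\nabla F|$ a.e., for all $F\in W^{1,2}(X)$ and
$0<t\le1$.

{\rm(R)} $(1+L)^{1/2}$ is an isomorphism of $\W(X)$ onto $L^p(X)$, and this
operator and its inverse have norms at most $R$.
\end{definition}

These are the gradient estimate and the Riesz transform inequality. They are known
to hold, with constants which do not depend on the dimension, in the following
cases.

(a) $X=\R^n$ with the Lebesgue measure. Here $K=1$ and $R=R(p)$, see \cite{St2}.

(b) $X$ is a complete Riemannian manifold and $d\mu=e^{-V}d\mathrm{vol}$, where
$V$ is smooth and $\mathrm{Ric}+\nabla^2V\ge-\lambda$, $\lambda\ge0$. Here
$K=e^\lambda$ and $R=R(p,\lambda)$, see Bakry \cite{Ba} and also \cite{CD}. This
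covers all log-concave measures on $\R^n$ with a smooth positive density.

(c) $X$ is an abstract Wiener space, $P_t$ is the Ornstein--Uhlenbeck semigroup
and $\nabla$ is the Malliavin gradient. Here $K=1$ and $R=R(p)$, see Meyer
\cite{Me}.

\noindent
For metric measure spaces of class $\mathrm{RCD}(-\lambda,\infty)$ we refer to
\cite{Sa} for (G) and to \cite{EXK} for (R).

Let us define the object which takes the place of the sharp maximal function. Put
$$
t_k:=4^{-k},\qquad Q_k:=P_{t_{k-1}-t_k}=P_{3t_k},\qquad x_k:=Z_{1-t_k},\qquad
\theta_*:=1-2^{-p'}.
$$
Fix an integer $N\ge1$. Going from fine scales to coarse ones, we associate with
$S$ the {\it weights} $\theta_k:X\to[0,\theta_*]$, $0\le k\le N$, by
\begin{equation}\label{theta}
\theta_N:=\theta_*\chi_S,\qquad
\frac{\theta_k}{1-\theta_k}:=2^{p'}\big(Q_{k+1}\theta_{k+1}^{p-1}\big)^{1/(p-1)}.
\end{equation}
(The bound $\theta_k\le\theta_*$ holds because the recursion is monotone and
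$\theta_*$ is its fixed point.) With $f\in L^p(S)$, extended by zero, we associate
the {\it averages}
\begin{equation}\label{aver}
A_N:=f,\qquad
A_k:=\frac{Q_{k+1}(\theta_{k+1}^{p-1}A_{k+1})}{Q_{k+1}\theta_{k+1}^{p-1}}
\qquad(0/0:=0).
\end{equation}
Going back from coarse scales to fine ones, we put
\begin{equation}\label{corr}
z_0:=0,\qquad g_k:=\theta_k(A_k-z_k),\qquad z_{k+1}:=Q_{k+1}(z_k+g_k).
\end{equation}
One may think of $\theta_k^{p-1}(x)$ as the relative capacity of $S$ seen from $x$
at the scale $2^{-k}$, of $z_k$ as an extension which uses only the coarser
scales, and of $g_k$ as its correction. The {\it trace functional} is
\begin{equation}\label{func}
\Nc_N(f):=\Big\|\Big(\sum_{k=0}^N4^kg_k(x_k)^2\Big)^{1/2}\Big\|_{L^p(\PP)}.
\end{equation}
It involves only the values of $f$, the set $S$ and the heat flow of $X$.

We can now state the main result.

\begin{theorem}\label{T1}
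Let $1<p<\infty$, let $X$ be a Bakry--\'Emery space, and let $S$ be an arbitrary
measurable subset of $X$. A function $f\in L^p(S)$ belongs to $\W(X)|_S$ if and
only if $\liminf_{N\to\infty}\Nc_N(f)<\infty$, and
$$
\|f\|_{\W(X)|_S}\approx\liminf_{N\to\infty}\Nc_N(f)\approx\sup_N\Nc_N(f).
$$
Furthermore, there is a bounded linear extension operator
$$
\Ext_S:\W(X)|_S\to\W(X).
$$
The constants of equivalence and the bound for $\|\Ext_S\|$ depend only on $p$,
$K$ and $R$.
\end{theorem}

Sets of measure zero are covered by the next theorem. For a closed set $S$ let
$S_\varepsilon:=\{x:\dist(x,S)<\varepsilon\}$, and let $\W_S(X)$ be the closure of
the space of all $F\in\W(X)$ which vanish a.e.\ on some $S_\varepsilon$. The {\it
trace} of $F$ on $S$ is its class in $\W(X)/\W_S(X)$. In $\R^n$ we have
$\W_S=\W_0(\R^n\setminus S)$. By the Havin--Bagby theorem \cite[Ch.~9]{AH} this
space consists of the functions which vanish quasi-everywhere on $S$, so we obtain
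the usual notion of trace.

\begin{theorem}\label{T2}
Let $1<p<\infty$ and let $X$ be a Bakry--\'Emery space. For every closed set
$S\subset X$ the trace map $\W(X)\to\W(X)/\W_S(X)$ has a linear right inverse of
norm at most $C(p,K,R)$.
\end{theorem}

Applying these theorems to the examples (a) and (c), we obtain a constant $C_p$,
depending on $p$ alone, with the following properties.

(i) For every $n$ and every open set $\Omega\subset\R^n$ there is a linear
projection of $\W(\R^n)$ onto $\W_0(\Omega)$ of norm at most $C_p$.

(ii) For every measurable subset $S$ of the Wiener space, the restrictions to $S$
of functions from $\W$ can be extended by a linear operator of norm at most $C_p$.

The range of $p$ cannot be enlarged. For $p=1$ there is no bounded linear
extension from a hyperplane \cite{Pe}. For $p=\infty$ the norms have to grow with
$n$, see \cite{MN}. For $p=2$ the extension of minimal Hilbert norm is linear, but
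for other $p$ no such argument is available.

Let us recall what was known. For arbitrary sets in $\R^n$ and $p>n$, linear
extension operators were constructed by Shvartsman \cite{S2} and, for all orders
of smoothness, by Fefferman, Israel and Luli \cite{FIL}. For $1<p\le n$ Tyulenev
\cite{T1} obtained operators with values in $W^{1,p-\varepsilon}$. The existence
of an operator with no loss in the exponent is question (Q3) of Problem A in that
paper. For doubling spaces with a Poincar\'e inequality he treated lower content
regular sets \cite{T2}. Haj{\l}asz, Koskela and Tuominen \cite{HKT} proved that
every $\W$-extension domain in $\R^n$, $p>1$, has a linear extension operator. All
these works use the doubling property, and their constants depend on the
dimension. Fefferman and Klartag \cite{FK} found uniform bounds on radially
symmetric binary trees.

Much less is known in infinite dimensions. Bogachev, Pilipenko and Shaposhnikov
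\cite{BPS} showed that a Sobolev function on a convex subset of a Gaussian space
may have no Sobolev extension. Apart from half-spaces, positive results appeared
only recently, for balls in a Hilbert space \cite{WZZ}. We know of no earlier
extension theorem or trace criterion for general sets in this setting. The main
point of Theorems \ref{T1} and \ref{T2} is that neither dimension nor doubling
plays any role in them. In particular, (ii) shows that every Sobolev extension
domain in the Wiener space has a linear extension operator.

Our last result says that some assumption on the geometry of $X$ is necessary.

\begin{theorem}\label{T3}
There exist a proper metric space $X$, a Borel measure on $X$ which is finite on
bounded sets, and a closed regular set $S\subset X$ such that for no
$p\in(1,\infty)$ is there a bounded linear extension operator from
$M^{1,p}(X)|_S$ into $M^{1,p}(X)$.
\end{theorem}

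The proof of Theorem \ref{T1} has three steps. The crucial one is made in Section
2. There we show that the recursions \eqref{aver} and \eqref{corr} give rise to
two Hardy operators which obey square function estimates on an {\it arbitrary}
filtered measure space (Theorems \ref{HB} and \ref{MD}). In Section 3 we apply
these estimates along the paths of the diffusion and prove that
$\Nc_N(F|_S)\le C\|F\|_{\W(X)}$. In Section 4 we obtain $\Ext_Sf$ as a weak limit
of the functions
\begin{equation}\label{FN}
F_N:=\sum_{k=0}^NP_{t_k}g_k,
\end{equation}
and we deduce Theorem \ref{T2}. Section 5 contains the proof of Theorem \ref{T3}.

Several ingredients have well-known prototypes. Formula \eqref{theta} is the
recursion for nonlinear capacities on trees, see \cite{PP}. The rule
\eqref{aver}--\eqref{corr} is modelled on optimal tracking of a random terminal
target, cf.\ \cite{BV}. Lemma \ref{hardy} is a martingale form of Hardy's
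inequality on trees \cite{ARS}, and the passage between different $\ell^q$-norms
is in the spirit of Wolff's inequality \cite{AH,COV}. Extensions built scale by
scale and obtained as weak limits occur in \cite{T1,T2}. The averaging argument of
Section 5 goes back to Lindenstrauss \cite{Li}.

\section{The weights and a family of associated Hardy operators.}

In this section $c,C$ are positive constants which depend only on $p$ and on the
exponents $\gamma,s$ occurring in the statements. In Sections 3 and 4 they may
also depend on $K$ and $R$. They never depend on $N$ or $S$.

Let $\Fc_0\subset\dots\subset\Fc_N$ be a filtration on a measure space whose
measure $\PP$ is $\sigma$-finite on $\Fc_0$, and let $\E_k$ be the conditional
expectation given $\Fc_k$. Splitting the space into $\Fc_0$-sets of finite
measure, we may assume in the proofs that $\PP$ is a probability. For a sequence
$v=(v_k)_{k=0}^N$ of random variables we put
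$$
\|v\|_{q,r}:=\Big\|\Big(\sum_k|v_k|^r\Big)^{1/r}\Big\|_{L^q(\PP)},\qquad
\|v\|_{q,\infty}:=\big\|\max_k|v_k|\big\|_{L^q(\PP)}.
$$
The letter $\Gamma$ always denotes an adapted sequence with
$0\le\Gamma_0\le\dots\le\Gamma_N$, and $\Delta\Gamma_k:=\Gamma_k-\Gamma_{k-1}$,
where $\Gamma_{-1}:=0$. A non-negative adapted sequence $v$ is {\it Carleson with
constant $B$} if $\E_j\sum_{k\ge j}v_k\le B$ for every $j$.

We begin with three standard facts.

\begin{lemma}\label{std}
Let $1\le q<\infty$ and let $v$ be non-negative and adapted.

{\rm(i)} If $Y\ge0$ and $\E_j\sum_{k\ge j}v_k\le\E_jY$ for every $j$, then
$\|v\|_{q,1}\le q\|Y\|_q$.

{\rm(ii)} If $v$ is Carleson with constant $B$, then
$$
\Big\|\sum_kv_k\Gamma_k\Big\|_q\le qB\|\Gamma_N\|_q,\qquad
\Big\|\Big(\sum_kv_k\Gamma_k^2\Big)^{1/2}\Big\|_p\le CB^{1/2}\|\Gamma_N\|_p.
$$

{\rm(iii)} If $v_0=0$, and $d_k\ge0$ satisfy $\E_{k-1}v_k\le\E_{k-1}d_k$ and
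$\E v_k^p\le\E d_k^p$ for $k\ge1$, then $\|v\|_{p,1}\le2p\|d\|_{p,1}$.
\end{lemma}

\begin{proof}
Part (i) is the Garsia--Neveu lemma \cite{Ga}. Writing
$\Gamma_k=\Gamma_j+\sum_{j<i\le k}\Delta\Gamma_i$, we get
$\E_j\sum_{k\ge j}v_k\Gamma_k\le B\,\E_j\Gamma_N$, so the first inequality in (ii)
follows from (i). For $p\ge2$ the second one is the first one applied to
$\Gamma^2$ with $q=p/2$. For $p<2$ we use the bound
$\sum v_k\Gamma_k^2\le\Gamma_N^{2-p}\sum v_k\Gamma_k^p$, H\"older's inequality,
and the first inequality for $\Gamma^p$ with $q=1$. For (iii) we apply (i) with
$Y=(\sum v_k^p)^{1/p}+\sum d_k$.
\end{proof}

Let now $\theta_k\in[0,\theta_*]$ be any adapted sequence such that
\begin{equation}\label{rec}
\theta_k^{p-1}=2\rho_k^{p-1}\,\E_k\theta_{k+1}^{p-1}\quad(k<N),\qquad
\text{where}\quad\rho_k:=2(1-\theta_k).
\end{equation}
This is the abstract form of \eqref{theta}. Note that
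\begin{equation}\label{lam}
1\le2\rho_k^{p-1}=\Big(\frac{1-\theta_k}{1-\theta_*}\Big)^{p-1}\le2^p,
\end{equation}
and that almost surely $\theta_j=0$ implies $\theta_k=0$ for all $k\ge j$. For
$j\le k$ we put
$$
W_{j,k}:=\rho_j\cdots\rho_{k-1}\,\theta_k/\theta_j\quad\text{if }\theta_j>0,
\qquad W_{j,k}:=0\quad\text{if }\theta_j=0.
$$
Then for $i\le j\le k$ we have
\begin{equation}\label{W}
W_{i,k}=W_{i,j}W_{j,k},\qquad
\E_jW_{j,k}^{p-1}=2^{j-k}\chi_{\{\theta_j>0\}}.
\end{equation}

\begin{lemma}\label{carl}
{\rm(i)} If $0<\gamma\le p-1$, then $\theta_k^\gamma$ is a supermartingale. For
every $\gamma>0$ the sequence $\theta_k^\gamma(\theta_*-\theta_k)$ is Carleson
with constant $C$.

{\rm(ii)} $\theta_j\,\E_j\sum_{k\ge j}W_{j,k}^p\le1$ for every $j$.
\end{lemma}

\begin{proof}
(i) We may assume that $\gamma\le p-1$. By Jensen's inequality, \eqref{rec} and
\eqref{lam},
$$
\E_k\theta_{k+1}^\gamma\le
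\theta_k^\gamma\Big(\frac{1-\theta_*}{1-\theta_k}\Big)^\gamma\le
\theta_k^\gamma-\min(1,\gamma)\,\theta_k^\gamma(\theta_*-\theta_k).
$$
Summing over $j\le k<N$ and bounding the term $k=N$ by $1$, we obtain the claim.

(ii) Put $I_k:=(\rho_j\cdots\rho_{k-1})^p\theta_k^{p-1}$. By \eqref{rec},
$\E_kI_{k+1}=(1-\theta_k)I_k$. Hence
$\E_j\sum_{k\ge j}\theta_kI_k\le I_j=\theta_j^{p-1}$. It remains to note that
$\theta_kI_k=\theta_j^pW_{j,k}^p$.
\end{proof}

For non-negative adapted sequences $\sigma$, $h$ and for $0<s<p$ we define the
Hardy operators
$$
(\Hc_s\sigma)_k:=\sum_{j\le k}\theta_j\sigma_jW_{j,k}^s,\qquad
(\Bc h)_j:=\theta_j\sum_{k\ge j}\E_j\big[W_{j,k}^{p-1}h_k\big].
$$
They are related by the identity
\begin{equation}\label{dual}
\sum_j\E\big[\sigma_j(\Bc h)_j\big]=\sum_k\E\big[h_k(\Hc_{p-1}\sigma)_k\big].
\end{equation}
When estimating $\Hc_s\sigma$ we may assume, by monotone convergence, that
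$\sigma$ is bounded. Then $\Hc_s\sigma\in L^{p/s}$ by Lemma \ref{carl}(ii).

\begin{lemma}\label{hardy}
Let $0<s<p$, $q=p/s$ and $\Phi=\Hc_s\sigma$. Then
\begin{equation}\label{H}
\sum_k\E\Phi_k^q\le q\sum_k\E\big[\sigma_k\Phi_k^{q-1}\big].
\end{equation}
In particular, $\|\Hc_s\sigma\|_{q,q}\le q\|\sigma\|_{q,q}$.
\end{lemma}

\begin{proof}
For non-negative numbers, $(\sum_ja_j)^q\le q\sum_ja_j(\sum_{i\le j}a_i)^{q-1}$.
We apply this with $a_j=\theta_j\sigma_jW_{j,k}^s$, $j\le k$. By \eqref{W},
$\sum_{i\le j}a_i=\Phi_jW_{j,k}^s$, so that
$$
\Phi_k^q\le q\sum_{j\le k}\sigma_j\Phi_j^{q-1}\,\theta_jW_{j,k}^p.
$$
Summation over $k$ and Lemma \ref{carl}(ii) give \eqref{H}. The last assertion
follows by H\"older's inequality.
\end{proof}

Sobolev functions will provide sequences whose $\ell^p$-norms over all scales are
infinite, so Lemma \ref{hardy} is not enough. The next lemma allows us to use the
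$\ell^\infty$-norm instead. Since $\theta_*>1/2$, we can fix
$\bar\theta:=\frac12(\frac12+\theta_*)\in(\frac12,\theta_*)$; then
$\bar\rho:=2(1-\bar\theta)<1$. We call an index $k$ {\it thin} (at a given sample
point) if $\theta_k\le\bar\theta$. By Lemma \ref{carl}(i),
\begin{equation}\label{thin}
\theta_k^\gamma\chi_{\{\theta_k\le\bar\theta\}}\quad
\text{is Carleson with constant $C$, for every }\gamma>0.
\end{equation}

\begin{lemma}\label{key}
Let $1\le s<p$ and $q=p/s$. Put
$$
\hat\sigma_k:=2^s\sum_{j\le k}\bar\rho^{\,k-j}\sigma_j,\qquad
\sigma'_k:=\hat\sigma_k\chi_{\{\theta_k\le\bar\theta\}}.
$$
Then $\Hc_s\sigma\le\hat\sigma+\Hc_s\sigma'$ and
$\|\Hc_s\sigma'\|_{q,q}\le C\|\sigma\|_{q,\infty}$.
\end{lemma}

\begin{proof}
Let $j\le i$, and suppose that none of the indices $j,\dots,i-1$ is thin. If
$j<i$, then $\theta_j>1/2$ and $W_{j,i}\le2\theta_i\bar\rho^{\,i-j}$. Since
$s\ge1$, we get
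\begin{equation}\label{run}
\theta_jW_{j,i}^s\le2^s\theta_i\bar\rho^{\,i-j},
\end{equation}
and this is also true for $j=i$. Consider the term $\theta_j\sigma_jW_{j,k}^s$ of
$(\Hc_s\sigma)_k$. If $[j,k]$ contains no thin index, then by \eqref{run} this
term is at most $2^s\bar\rho^{\,k-j}\sigma_j$. Otherwise let $i$ be the first thin
index in $[j,k]$. By \eqref{W} and \eqref{run} the term is at most
$\theta_i\,2^s\bar\rho^{\,i-j}\sigma_jW_{i,k}^s$. Summing over $j$, we obtain the
first assertion.

Let us prove the second one. Put $\Phi:=\Hc_s\sigma'$ and
$\Gamma_k:=\max_{j\le k}\hat\sigma_j$. Then
$\|\Gamma_N\|_q\le C\|\sigma\|_{q,\infty}$, and
\begin{equation}\label{step}
\Phi_k=W_{k-1,k}^s\Phi_{k-1}+\theta_k\sigma'_k,\qquad k\ge1.
\end{equation}
We have $s(q-1)=p-s\in(0,p-1]$. Hence, by \eqref{W} and Jensen's inequality,
$$
\E_{k-1}W_{k-1,k}^{s(q-1)}\le2^{-(p-s)/(p-1)}<1.
$$
Using the inequality $(a+b)^{q-1}\le(1+\varepsilon)a^{q-1}+C_\varepsilon b^{q-1}$
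with a small $\varepsilon$, we find $\beta=\beta(p,s)<1$ such that
$$
\E_{k-1}\Phi_k^{q-1}\le\beta\Phi_{k-1}^{q-1}+C\,\E_{k-1}(\theta_k\sigma_k')^{q-1}.
$$
We multiply this by $\Gamma_{k-1}$ and add $\E[\Delta\Gamma_k\Phi_k^{q-1}]$:
$$
\E\big[\Gamma_k\Phi_k^{q-1}\big]\le\beta\,\E\big[\Gamma_{k-1}\Phi_{k-1}^{q-1}\big]
+\E\big[\Delta\Gamma_k\Phi_k^{q-1}\big]
+C\,\E\big[\theta_k^{q-1}\chi_{\{\theta_k\le\bar\theta\}}\Gamma_k^q\big].
$$
For $k=0$ this holds trivially without the first term on the right. We sum over
$k$ and absorb the first terms into the left-hand side. The second terms are
estimated by H\"older's inequality and the bound
$\sum(\Delta\Gamma_k)^q\le\Gamma_N^q$, and the third terms by \eqref{thin} and
Lemma \ref{std}(ii). Since $\sigma'_k\le\Gamma_k$, inequality \eqref{H} now gives
$$
\|\Phi\|_{q,q}^q\le q\sum_k\E\big[\Gamma_k\Phi_k^{q-1}\big]\le
C\|\Gamma_N\|_q\|\Phi\|_{q,q}^{q-1}+C\|\Gamma_N\|_q^q.
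$$
Therefore $\|\Phi\|_{q,q}\le C\|\Gamma_N\|_q$.
\end{proof}

We come to the two main results of this section.

\begin{theorem}\label{HB}
For all non-negative adapted sequences $\sigma$ and $h$,
$$
\|\Hc_1\sigma\|_{p,2}\le C\|\sigma\|_{p,2},\qquad
\|\Bc h\|_{p,2}\le C\|h\|_{p,1}.
$$
\end{theorem}

\begin{proof}
We apply Lemma \ref{key} with $s=1$ and keep the notation of its proof. By Young's
inequality for convolutions, $\|\hat\sigma\|_{p,2}\le C\|\sigma\|_{p,2}$. It
remains to estimate $\Phi=\Hc_1\sigma'$. If $p\le2$, then
$\|\Phi\|_{p,2}\le\|\Phi\|_{p,p}\le C\|\sigma\|_{p,\infty}$. Let $p>2$. Then
$\E_{k-1}W_{k-1,k}\le2^{-1/(p-1)}<1$, and iteration of \eqref{step} yields
$$
\E_j\sum_{k\ge j}\Phi_k\le C\Phi_j+C\,\E_j\sum_{k>j}\theta_k\sigma_k'\le
C\,\E_j\Big[\max_k\Phi_k+\sum_k\theta_k\chi_{\{\theta_k\le\bar\theta\}}\Gamma_k\Big].
$$
By Lemma \ref{std}(i), (ii) and \eqref{thin},
$$
\|\Phi\|_{p,2}\le\|\Phi\|_{p,1}\le C\|\Phi\|_{p,p}+C\|\Gamma_N\|_p\le
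C\|\sigma\|_{p,\infty}.
$$
This proves the first inequality.

We turn to $\Bc$. Identity \eqref{dual} and Lemma \ref{hardy} with $s=p-1$ show
that $\|\Bc h\|_{p,p}\le p'\|h\|_{p,p}$. This settles the case $p\le2$. Let $p>2$.
Take $\psi\ge0$ with $\|\psi\|_{p'}\le1$ and put $\sigma_j:=\E_j\psi$. By Doob's
inequality $\|\sigma\|_{p',\infty}\le p$. Lemma \ref{key} with $s=p-1>1$ gives
$\|\Hc_{p-1}\sigma\|_{p',\infty}\le C$. Hence, by \eqref{dual},
$$
\E\Big[\psi\sum_j(\Bc h)_j\Big]=\sum_k\E\big[h_k(\Hc_{p-1}\sigma)_k\big]\le
C\|h\|_{p,1}.
$$
Thus $\|\Bc h\|_{p,2}\le\|\Bc h\|_{p,1}\le C\|h\|_{p,1}$.
\end{proof}

\begin{theorem}\label{MD}
Let $D_1,\dots,D_N$ be adapted, and suppose that
$$
\E_{k-1}D_k=0,\qquad\E_{k-1}|D_k|^{4p}\le\Gamma_{k-1}^{4p}.
$$
Then the sequence $b_j:=\theta_j\sum_{k>j}\E_j[W_{j,k}^{p-1}D_k]$ satisfies
$\|b\|_{p,2}\le C\|\Gamma_N\|_p$.
\end{theorem}

\begin{proof}
Put $r:=4p$ and write $D_k=\Gamma_{k-1}\xi_k$, where $\E_{k-1}\xi_k=0$ and
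$\E_{k-1}|\xi_k|^r\le1$. Since
$\Gamma_{k-1}=\Gamma_j+\sum_{j<i<k}\Delta\Gamma_i$, we have
$b_j=\Gamma_j\Xi_j+b_j'$ with
$$
\Xi_j:=\theta_j\sum_{k>j}\E_j\big[W_{j,k}^{p-1}\xi_k\big],\qquad
b'_j:=\theta_j\sum_{j<i<k}\E_j\big[W_{j,k}^{p-1}\Delta\Gamma_i\,\xi_k\big].
$$

{\it The first part.} By Lemma \ref{std}(ii) it suffices to show that $\Xi_j^2$ is
Carleson with constant $C$. Let $1\le m\le N-j$. On the set $\{\theta_j>0\}$ put
$Y:=2^mW_{j,j+m}^{p-1}$. By \eqref{W} and \eqref{lam},
$$
\E_jY=1,\qquad(\theta_{j+m}/\theta_*)^{p-1}\le Y\le2^{pm}\theta_j^{1-p}.
$$
Consequently $|Y-1|\le2^{pm}\theta_j^{1-p}$ and
$$
\E_j|Y-1|=2\,\E_j(1-Y)_+\le2\epsilon_{j,m},\qquad\text{where}\quad
\epsilon_{j,m}:=\E_j\big[1-(\theta_{j+m}/\theta_*)^{p-1}\big]\in[0,1].
$$
Since $\E_j\xi_{j+m}=0$ and $1/r'\ge1/2$, H\"older's inequality gives
$$
|\E_j[Y\xi_{j+m}]|\le\big(\E_j|Y-1|^{r'}\big)^{1/r'}\le
\big(2^{pm}\theta_j^{1-p}\big)^{1/r}(2\epsilon_{j,m})^{1/r'}\le
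2\cdot2^{m/4}\theta_j^{-1/4}\epsilon_{j,m}^{1/2}.
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{Xi}
\Xi_j^2\le C\sum_{m=1}^{N-j}2^{-3m/4}\,\theta_j\epsilon_{j,m}.
\end{equation}
Put $\gamma:=\min(1,p-1)$, $\varphi_k:=\theta_k^\gamma$ and
$\varphi_*:=\theta_*^\gamma$. Then $\theta_j\le\varphi_j\le1$,
$\epsilon_{j,m}\le C\,\E_j(\varphi_*-\varphi_{j+m})$ and
$\varphi_*-\varphi_j\le C(\theta_*-\theta_j)$. As $\varphi$ is a supermartingale,
$$
\theta_j\epsilon_{j,m}\le C\theta_j^\gamma(\theta_*-\theta_j)
+C(\varphi_j-\E_j\varphi_{j+m}).
$$
For a fixed $m$, regard both terms as sequences in $j\le N-m$. The first one is
Carleson by Lemma \ref{carl}(i). The second one is Carleson with constant $Cm$,
because its conditional sums telescope. By \eqref{Xi}, $\Xi_j^2$ is Carleson with
constant $C\sum_mm2^{-3m/4}$.

{\it The second part.} Put $\xi_k^{(m)}:=|\xi_k|\chi_{\{|\xi_k|>2^{m/2}\}}$. In
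the definition of $b_j'$ we use the bound $|\xi_k|\le2^{(k-i)/2}+\xi_k^{(k-i)}$.
By \eqref{W},
$$
\sum_{k>i}2^{(k-i)/2}\,\E_j\big[W_{j,k}^{p-1}\Delta\Gamma_i\big]\le
3\,\E_j\big[W_{j,i}^{p-1}\Delta\Gamma_i\big].
$$
Hence $|b_j'|\le(\Bc h)_j$, where
$$
h_k:=3\Delta\Gamma_k+\sum_{1\le m<k}\Delta\Gamma_{k-m}\,\xi_k^{(m)}.
$$
By Chebyshev's inequality,
$\big(\E_{k-1}(\xi_k^{(m)})^p\big)^{1/p}\le2^{-m(r-p)/(2p)}=2^{-3m/2}$. For each
$m$ we apply Lemma \ref{std}(iii) with $v_k=\Delta\Gamma_{k-m}\xi_k^{(m)}$ and
$d_k=2^{-3m/2}\Delta\Gamma_{k-m}$ for $k>m$, the other terms being zero. Summation
over $m$ gives $\|h\|_{p,1}\le C\|\Gamma_N\|_p$. By Theorem \ref{HB},
$\|b'\|_{p,2}\le C\|\Gamma_N\|_p$.
\end{proof}

\section{The trace functional: an estimate for restrictions.}

From now on $X$ is a Bakry--\'Emery space, and $\Fc_k$ is the $\sigma$-algebra
generated by the diffusion up to the time $s_k:=1-t_k$. Every $x_k=Z_{s_k}$ has
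the law $\mu$, and by the Markov property
\begin{equation}\label{markov}
\E_k\phi(x_{k+1})=(Q_{k+1}\phi)(x_k),\qquad\E_k\phi(Z_1)=(P_{t_k}\phi)(x_k).
\end{equation}
By symmetry, we also have $\E[\phi(x_k)\,|\,x_{k+1}]=(Q_{k+1}\phi)(x_{k+1})$. When
a function on $X$ with the subscript $k$ occurs under $\E$ or inside
$\|\cdot\|_{q,r}$, it is understood to be evaluated at $x_k$. With this convention
the weights \eqref{theta} satisfy \eqref{rec}, and $\Nc_N(f)=\|(2^kg_k)\|_{p,2}$.

Definition \eqref{aver} can be rewritten as
\begin{equation}\label{aver2}
\theta_k^{p-1}A_k=2\rho_k^{p-1}Q_{k+1}(\theta_{k+1}^{p-1}A_{k+1}).
\end{equation}
By Jensen's inequality,
$\theta_k^{p-1}|A_k|^p\le2^pQ_{k+1}(\theta_{k+1}^{p-1}|A_{k+1}|^p)$. Hence, for a
fixed $N$, the maps $f\mapsto g_k$ are bounded linear operators from $L^p(S)$ into
$L^p(X)$, and $\Nc_N$ is a continuous seminorm on $L^p(S)$.

We need two classical results. Both hold for $1<r<\infty$ with constants depending
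only on $r$.

{\it Stein's inequality} \cite[Ch.~IV]{St1}. If $\mathcal G_k$ is an increasing or
a decreasing sequence of $\sigma$-algebras, then
$\|(\E[v_k|\mathcal G_k])\|_{r,2}\le C_r\|v\|_{r,2}$ for every sequence $v$.

{\it Cowling's theorem} \cite{Co}. Let $e^{-tL}$ be a symmetric Markov semigroup,
and let $m$ be a bounded holomorphic function in the half-plane
$\operatorname{Re}z>0$ which is continuous at $0$. Then
$\|m(L)\|_{L^r\to L^r}\le C_r\sup|m|$.

\begin{lemma}\label{LP}
Let $m_0,\dots,m_N$ be as in Cowling's theorem, and let $\sum_k|m_k(z)|\le B$ for
$\operatorname{Re}z>0$. Then for $1<r<\infty$ and $\psi\in L^r(X)$
$$
\big\|\big(P_{t_k}m_k(L)\psi\big)\big\|_{r,2}\le C_rB\|\psi\|_r.
$$
\end{lemma}

\begin{proof}
Cowling's theorem for the functions $\sum\pm m_k$ and Khintchine's inequality show
that $(\sum|m_k(L)\psi|^2)^{1/2}$ has norm at most $C_rB\|\psi\|_r$ in $L^r(X)$.
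By \eqref{markov}, $(P_{t_k}m_k(L)\psi)(x_k)=\E_k[(m_k(L)\psi)(Z_1)]$. It remains
to apply Stein's inequality.
\end{proof}

Let $F\in\W(X)\cap W^{1,2}(X)$. We put $u_k:=P_{t_k}F$ and
$$
\delta_0:=u_0,\qquad\delta_k:=2^k(u_k-Q_ku_{k-1}),\qquad
D_k:=2^k\big(u_k(x_k)-u_{k-1}(x_{k-1})\big),\quad k\ge1.
$$

\begin{lemma}\label{delta}
We have $\|\delta\|_{p,2}+2^N\|F-u_N\|_p\le C\|F\|_{\W(X)}$.
\end{lemma}

\begin{proof}
Let $\psi:=(1+L)^{1/2}F$. By (R), $\|\psi\|_p\le R\|F\|_{\W(X)}$. We have
$\delta_k=P_{t_k}m_k(L)\psi$, where
$$
m_0(z):=(1+z)^{-1/2},\qquad m_k(z):=2^k(1-e^{-6t_kz})(1+z)^{-1/2},\quad k\ge1.
$$
For $\operatorname{Re}z>0$ we have $|m_0(z)|\le1$ and
$|m_k(z)|\le6\min(2^{-k}|z|^{1/2},2^k|z|^{-1/2})$. So $\sum|m_k|\le C$, and Lemma
\ref{LP} applies. The second term is estimated by Cowling's theorem for the
function $2^N(1-e^{-t_Nz})(1+z)^{-1/2}$.
\end{proof}

The next lemma is the only place where (G) is used.

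\begin{lemma}\label{split}
There are a sequence $\Gamma$ and a decomposition $D_k=D'_k+D''_k$ into adapted
sequences such that $\E_{k-1}D'_k=0$, $\E_{k-1}|D_k'|^{4p}\le C\Gamma_{k-1}^{4p}$
and
$$
\|\Gamma_N\|_p+\|D''\|_{p,1}\le C\|\,|\nabla F|\,\|_p.
$$
\end{lemma}

\begin{proof}
Let $G_s$ be a right-continuous version of the martingale
$(P_{1-s}|\nabla F|)(Z_s)$, $0\le s\le1$. Put $G^*_s:=K\sup_{v\le s}G_v$ and
$\Gamma_k:=G^*_{s_k}$. By Doob's inequality,
$\|\Gamma_N\|_p\le Kp'\|\,|\nabla F|\,\|_p$. Let $M$ be the martingale
\eqref{ito}. Then $D_k=2^k(M_{s_k}-M_{s_{k-1}})$, and
$d\langle M\rangle_s\le2(G^*_s)^2ds$ by (G). For $s_{k-1}<s\le s_k$ put
$H_s:=\Gamma_{k-1}/G_s^*$, where $0/0:=1$, and define
$$
D_k':=2^k\int_{s_{k-1}}^{s_k}H_s\,dM_s,\qquad
D_k'':=2^k\int_{s_{k-1}}^{s_k}(1-H_s)\,dM_s.
$$
Since $s_k-s_{k-1}=3\cdot4^{-k}$, the quadratic variations of these two continuous
martingales are at most $6\Gamma_{k-1}^2$ and $6(\Delta\Gamma_k)^2$ respectively.
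The Burkholder--Davis--Gundy inequalities give
$$
\E_{k-1}|D_k'|^{4p}\le C\Gamma_{k-1}^{4p},\qquad
\E_{k-1}|D_k''|\le C\,\E_{k-1}\Delta\Gamma_k,\qquad
\E|D_k''|^p\le C\,\E(\Delta\Gamma_k)^p.
$$
By Lemma \ref{std}(iii), $\|D''\|_{p,1}\le C\|\Gamma_N\|_p$.
\end{proof}

\begin{theorem}\label{direct}
For every measurable set $S$, every $F\in\W(X)$ and every $N$,
$$
\Nc_N(F|_S)\le C\|F\|_{\W(X)}.
$$
\end{theorem}

\begin{proof}
By (R), the functions $(1+L)^{-1/2}\psi$ with $\psi\in L^p\cap L^2$ are dense in
$\W(X)$. Since $\Nc_N$ is continuous, we may assume that $F\in W^{1,2}(X)$. Let
$A_k,z_k,g_k$ correspond to $f=F|_S$, and put
$$
\alpha_k:=2^k\theta_k(A_k-u_k),\qquad w_k:=2^k(z_k-u_k).
$$
Then $2^kg_k=\alpha_k-\theta_kw_k$. We estimate the two terms separately.

{\it The averages.} We iterate \eqref{aver2} and recall that $A_N=F$ wherever
$\theta_N>0$. This shows that on the set $\{\theta_j>0\}$
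$$
A_j(x_j)=\E_j[Y_NF(x_N)],\qquad\text{where}\quad Y_k:=2^{k-j}W_{j,k}^{p-1}.
$$
By \eqref{W}, on this set $(Y_k)_{k\ge j}$ is a martingale with $Y_j=1$. Further,
$$
F(x_N)-u_j(x_j)=\sum_{k>j}2^{-k}D_k+2^{-N}\zeta,\qquad
\zeta:=2^N(F-u_N)(x_N).
$$
Therefore, on the whole space,
$$
\alpha_j(x_j)=\theta_j\sum_{k>j}\E_j\big[W_{j,k}^{p-1}D_k\big]
+\theta_j\,\E_j\big[W_{j,N}^{p-1}\zeta\big].
$$
We substitute $D_k=D'_k+D''_k$ from Lemma \ref{split}. The contribution of $D'$ is
estimated by Theorem \ref{MD}, applied with a constant multiple of $\Gamma$. The
remaining terms are bounded in absolute value by $(\Bc h)_j$, where $h_0:=0$,
$h_k:=|D_k''|$ for $0<k<N$, and $h_N:=|D_N''|+|\zeta|$. Theorem \ref{HB} and
Lemmas \ref{delta} and \ref{split} give
\begin{equation}\label{alpha}
\|\alpha\|_{p,2}\le C\|F\|_{\W(X)}.
\end{equation}

{\it The coarse scales.} By \eqref{corr},
$z_k+g_k-u_k=(1-\theta_k)(z_k-u_k)+\theta_k(A_k-u_k)$. Hence
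$$
w_0=-\delta_0,\qquad w_{k+1}=Q_{k+1}(\rho_kw_k+2\alpha_k)-\delta_{k+1}.
$$
Define adapted random variables by $\sigma_0:=|\delta_0(x_0)|$, $E_0:=\sigma_0$ and
$$
\sigma_{k+1}:=2|\alpha_k(x_k)|+|\delta_{k+1}(x_{k+1})|,\qquad
E_{k+1}:=\rho_k(x_k)E_k+\sigma_{k+1}.
$$
Then $\theta_kE_k=(\Hc_1\sigma)_k$. Let $\Psi$ be $\Fc_k$-measurable and
$\E[\Psi|x_k]=\phi(x_k)$. By the Markov property and symmetry,
$\E[\Psi|x_{k+1}]=(Q_{k+1}\phi)(x_{k+1})$. It follows by induction that
$|w_k(x_k)|\le\E[E_k|x_k]$. Using the Markov property once more, we obtain
$$
|\theta_kw_k|(x_k)\le\E\big[(\Hc_1\sigma)_k\,\big|\,x_k\big]
=\E\big[(\Hc_1\sigma)_k\,\big|\,x_k,\dots,x_N\big].
$$
The $\sigma$-algebras on the right decrease with $k$. By Stein's inequality and
Theorem \ref{HB},
$$
\|(\theta_kw_k)\|_{p,2}\le C\|\Hc_1\sigma\|_{p,2}\le C\|\sigma\|_{p,2}\le
C(\|\alpha\|_{p,2}+\|\delta\|_{p,2}).
$$
Together with \eqref{alpha} and Lemma \ref{delta}, this proves the theorem.
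\end{proof}

\section{The extension operator: proof of Theorems \ref{T1} and \ref{T2}.}

Our aim is to estimate the functions $F_N$ defined by \eqref{FN}. We first prove a
dual inequality. It does not follow directly from Lemma \ref{LP}, and we use
complex interpolation in the manner of \cite{St1}.

\begin{lemma}\label{synth}
For every $\psi\in L^{p'}(X)\cap L^2(X)$,
$$
\big\|\big(2^{-k}(1+L)^{1/2}P_{t_k}\psi\big)\big\|_{p',2}\le C\|\psi\|_{p'}.
$$
\end{lemma}

\begin{proof}
Choose $J=J(p)>0$ so large that the number $r$ defined by
$$
\frac1{p'}=\frac{J}{J+1}\cdot\frac1r+\frac1{J+1}\cdot\frac12
$$
lies in $(1,\infty)$. For $-1\le\operatorname{Re}w\le J$ consider the analytic
family of operators
$$
T_w\psi:=\Big(\big(P_{t_k}m_{k,w}(L)\psi\big)(x_k)\Big)_{k=0}^N,\qquad
m_{k,w}(z):=2^{-k}(1+z)^{1/2}(1+t_kz)^w.
$$
We have
$$
\sup_{\lambda\ge0}\ \sum_{k\ge0}t_k(1+\lambda)(1+t_k\lambda)^{2J}e^{-2t_k\lambda}\le C.
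$$
Hence, by the spectral theorem, $\|T_w\psi\|_{2,2}\le C\|\psi\|_2$ in the whole
strip. If $\operatorname{Re}w=-1$ and $\operatorname{Re}z>0$, then
$$
\sum_k|m_{k,w}(z)|\le e^{\pi|\operatorname{Im}w|/2}
\sum_{k\ge0}\frac{2^{-k}(1+|z|)^{1/2}}{\max(1,4^{-k}|z|)}\le
Ce^{\pi|\operatorname{Im}w|/2}.
$$
By Lemma \ref{LP},
$\|T_w\psi\|_{r,2}\le Ce^{\pi|\operatorname{Im}w|/2}\|\psi\|_r$ on this line.
Stein's interpolation theorem for analytic families now gives
$\|T_0\psi\|_{p',2}\le C\|\psi\|_{p'}$.
\end{proof}

\begin{lemma}\label{FNest}
For every $f\in L^p(S)$ we have $\|F_N\|_{\W(X)}\le C\Nc_N(f)$.
\end{lemma}

\begin{proof}
The semigroup $P_t$ is analytic on $L^p$, so $F_N$ lies in the domain of
$(1+L)^{1/2}$. For $\psi\in L^{p'}\cap L^2$ we have, by symmetry,
$$
\int_X\psi\,(1+L)^{1/2}F_N\,d\mu=
\sum_k\E\Big[2^kg_k(x_k)\cdot2^{-k}\big((1+L)^{1/2}P_{t_k}\psi\big)(x_k)\Big].
$$
By H\"older's inequality and Lemma \ref{synth}, the right-hand side is at most
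$C\Nc_N(f)\|\psi\|_{p'}$ in absolute value. It remains to apply (R).
\end{proof}

\begin{lemma}\label{onS}
Let $f\in L^p(S)$, and let $\psi\in L^{p'}(X)$ vanish outside $S$. Then
$$
\Big|\int_S(F_N-f)\psi\,d\mu\Big|\le
\Nc_N(f)\big(2^{-N}\|\psi\|_{p'}+2\|P_{t_N}\psi-\psi\|_{p'}\big).
$$
\end{lemma}

\begin{proof}
Put $y_k:=z_k+g_k$. Since $P_{t_k}z_k=P_{t_{k-1}}y_{k-1}$ for $k\ge1$, the sum
\eqref{FN} telescopes and $F_N=P_{t_N}y_N$. By \eqref{func},
$\|g_k\|_p\le2^{-k}\Nc_N(f)$, so that $\|y_N\|_p\le\sum\|g_k\|_p\le2\Nc_N(f)$. On
$S$ we have $g_N=\theta_*(f-z_N)$ and $y_N-f=(1-\theta_*)(z_N-f)$. As
$\theta_*>1/2$, this gives $|y_N-f|\le|g_N|$ on $S$. The lemma now follows from
the identity
$$
\int_S(F_N-f)\psi\,d\mu=\int_S(y_N-f)\psi\,d\mu+\int_Xy_N(P_{t_N}\psi-\psi)\,d\mu.
\eqno\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Theorem \ref{direct},
\begin{equation}\label{upper}
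\sup_N\Nc_N(f)\le C\|f\|_{\W(X)|_S}.
\end{equation}
Conversely, let $f\in L^p(S)$, and suppose that $\Nc_N(f)$ tends to a finite limit
$a$ along a subsequence. By (R), the space $\W(X)$ is reflexive. By Lemma
\ref{FNest}, a further subsequence of $F_N$ converges weakly to a function $F$
with $\|F\|_{\W(X)}\le Ca$. Lemma \ref{onS} and the strong continuity of $P_t$ on
$L^{p'}$ show that $F|_S=f$. Thus
$$
\|f\|_{\W(X)|_S}\le C\liminf_{N\to\infty}\Nc_N(f).
$$
This proves the criterion and the equivalence of the norms.

Fix a free ultrafilter on the positive integers. For $f\in\W(X)|_S$ the sequence
$F_N$ is bounded in $\W(X)$ by $C\|f\|_{\W(X)|_S}$, in view of \eqref{upper} and
Lemma \ref{FNest}. We define $\Ext_Sf$ as its weak limit along the ultrafilter.
Every $F_N$ depends linearly on $f$, so $\Ext_S$ is linear and $\|\Ext_S\|\le C$.
By Lemma \ref{onS}, $(\Ext_Sf)|_S=f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
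For $F\in\W(X)$ put $T_jF:=\Ext_{S_{1/j}}(F|_{S_{1/j}})$. By Theorem \ref{T1},
$\|T_j\|\le C$ for all $j$. Let $TF$ be the weak limit of $T_jF$ along a fixed
free ultrafilter. Then $T$ is linear and $\|T\|\le C$. The function $F-T_jF$
vanishes a.e.\ on $S_{1/j}$, and $\W_S(X)$ is weakly closed. Hence
$F-TF\in\W_S(X)$. If $F$ vanishes a.e.\ on some $S_\varepsilon$, then $T_jF=0$ for
large $j$, so $TF=0$. By continuity, $T$ vanishes on $\W_S(X)$. Therefore $T$
induces an operator on $\W(X)/\W_S(X)$, which is the required right inverse.
\end{proof}

\section{Regular sets without doubling: proof of Theorem \ref{T3}.}

Fix $\Lambda>1$. It is classical that there are a finite dimensional normed space
$E$ and a subspace $E_0$ such that every linear projection of $E$ onto $E_0$ has
norm at least $\Lambda$. Let $m:=\dim E_0$, and let $E_1$ be an algebraic
complement of $E_0$. Let $B_0$ be the closed unit ball of $E_0$, and let $\nu_0$
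be the Lebesgue measure on $B_0$, normalized to have mass $1$. Put
$B_0':=(1-\frac1{2m})B_0$, so that $\nu_0(B_0')\ge1/2$. Choose a smooth function
$\eta$ on $E_0$, supported in the interior of $B_0'$, with $0\le\eta\le4$ and
$\int\eta\,d\nu_0=1$. Then choose $\varepsilon>0$ so that
\begin{equation}\label{eps}
(2m+1)\varepsilon\le\frac1{2m},\qquad
24\,\varepsilon\Lambda\sup_{e\in B_0}\|\partial_e\eta\|_\infty\le1.
\end{equation}
Let $B_1$ be the closed ball of radius $\varepsilon$ in $E_1$, with the normalized
Lebesgue measure $\nu_1$. We put
$$
X_\Lambda:=B_0\cup(B_0'+B_1),\qquad S_\Lambda:=B_0,\qquad
\mu:=\nu_0+\nu_0|_{B_0'}\otimes\nu_1,
$$
and we give $X_\Lambda$ the metric of $E$. Note that $\mu(X_\Lambda)\le2$.

\begin{lemma}\label{reg}
For all $x\in S_\Lambda$ and $r>0$ we have
$\mu(B(x,r))\le4\mu(B(x,r)\cap S_\Lambda)$.
\end{lemma}

\begin{proof}
It suffices to show that for $y\in B_1$ the section
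$U:=\{x'\in B_0':\|x'+y-x\|<r\}$ satisfies $\nu_0(U)\le3\nu_0(B(x,r))$. Let
$r\ge m\varepsilon$. Then $U\subset B_0\cap B(x,r+\varepsilon)$, and by the
convexity of $B_0$ this set has measure at most
$(1+\varepsilon/r)^m\nu_0(B(x,r))\le3\nu_0(B(x,r))$. Let $r<m\varepsilon$ and
$U\ne\emptyset$. By \eqref{eps}, $\|x\|+r\le1$, so $B_0$ contains the whole
central section, by $E_0$, of the ball of $E$ with center $x$ and radius $r$. By
Brunn's theorem, no parallel section has larger volume.
\end{proof}

\begin{lemma}\label{low}
Every linear extension operator
$T:M^{1,p}(X_\Lambda)|_{S_\Lambda}\to M^{1,p}(X_\Lambda)$ has norm at least
$\Lambda/192$.
\end{lemma}

\begin{proof}
We may assume that $\|T\|\le\Lambda$. Let $\ell\in E_0^*$. Its Hahn--Banach
extension to $E$ has norm at most $5\|\ell\|$ in $M^{1,p}(X_\Lambda)$. Hence
$F:=T\ell$ has a generalized gradient $g$ with $\|g\|_p\le6\|T\|\|\ell\|$, and so
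$\|g\|_1\le12\|T\|\|\ell\|$. On the convex body $B_0'+B_1$ the function $F$ is an
ordinary Sobolev function, and its differential satisfies $\|dF\|_{E^*}\le2g$ a.e.
Define a linear map $V:E_0^*\to E^*$ by
$$
V\ell:=\iint\eta(x)\,dF(x+y)\,d\nu_0(x)\,d\nu_1(y).
$$
Then $\|V\|\le96\|T\|$. Since $F=\ell$ a.e.\ on $B_0$, we have
$|F(x+y)-\ell(x)|\le\varepsilon(g(x+y)+g(x))$ for a.e.\ $(x,y)\in B_0'\times B_1$.
Let $e\in B_0$. Integrating by parts and using \eqref{eps}, we obtain
$$
|(V\ell)(e)-\ell(e)|=
\Big|\iint\partial_e\eta(x)\,(F(x+y)-\ell(x))\,d\nu_0\,d\nu_1\Big|\le
\varepsilon\|\partial_e\eta\|_\infty\|g\|_1\le\tfrac12\|\ell\|.
$$
Thus, if $\pi:E^*\to E_0^*$ is the restriction map, then $\|\pi V-I\|\le1/2$. The
operator $V(\pi V)^{-1}$ is a right inverse of $\pi$ of norm at most $192\|T\|$.
Its adjoint is a projection of $E$ onto $E_0$, so $\Lambda\le192\|T\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
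Let $X$ be the disjoint union of the compact spaces $X_j$, $j=2,3,\dots$,
constructed above with $\Lambda=j$, each with its own measure. For $i\ne j$ we
declare the distance between points of $X_i$ and $X_j$ to be $4+\max(i,j)$. Then
$X$ is proper, and bounded sets have finite measure. By Lemma \ref{reg}, the
closed set $S:=\bigcup_jS_j$ is regular. If $g$ is a generalized gradient of $F$
on $X_j$, then $(g+|F|)\chi_{X_j}$ is a generalized gradient of the extension of
$F$ by zero to $X$. Consequently, a bounded linear extension operator $T$ for $S$
would give, for every $j$, a linear extension operator for $S_j\subset X_j$ of
norm at most $2\|T\|$. This contradicts Lemma \ref{low}.
\end{proof}

\end{document}
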